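\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\Vc}{{\mathcal V}}
\newcommand{\Wc}{{\mathcal W}}
\newcommand{\OM}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
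\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{3D viscous incompressible fluid around arbitrary obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Leray solutions of the Navier-Stokes equations outside an arbitrary bounded sequence of compact obstacles in $\R^3$. We prove that the obstacles have no effect in the limit if and only if their capacity tends to zero. In general, the limit equation contains a friction term comparable to the one which appears for the Laplace equation. The proof rests on an approximation theorem for divergence free fields which needs no geometric assumption. This theorem also shows that solenoidal test fields are dense among the divergence free fields of $H^1_0(\OM)$, for every bounded open set $\OM\subset\R^N$.
\end{abstract}

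\maketitle

\section{Introduction}

Lacave \cite{lacave} proved that a three-dimensional viscous fluid does not feel an obstacle which shrinks to a $C^2$ curve. Here we remove all assumptions on the shape of the obstacles. We fix a ball $B_{r_0}=B(0,r_0)\subset \R^3$, and we call {\it obstacle} any compact subset of $B_{r_0}$. Given a sequence of obstacles $\Cc_n$, the fluid fills $\OM_n:=\R^3\setminus\Cc_n$ and its velocity solves
\begin{equation}\label{NS}
\pd_t u^n-\nu\Delta u^n+u^n\cdot\na u^n=-\na p^n,\quad \diver u^n=0\quad\text{in }\OM_n,\qquad u^n=0\quad\text{on }\pd\OM_n .
\end{equation}

{\it Our goal is to describe the limits of $u^n$ for every such sequence, and to decide exactly when the obstacles disappear.}

\subsection{Leray solutions}

For an open set $\OM\subset\R^N$, let $V(\OM)$ be the space of divergence free fields in $C_c^\infty(\OM)$. Its closures in $L^2$ and in $H^1$ are denoted by $\Hc(\OM)$ and $\Vc(\OM)$, and $\Pb_\OM$ is the orthogonal projection of $L^2$ onto $\Hc(\OM)$. Functions on $\OM$ are always extended by zero.

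The following definition covers both \eqref{NS} and its limits. Let $\Wc$ be a space of divergence free fields of $H^1(\R^3)$, with closure $\overline\Wc$ in $L^2$. Let $\Ec$ be a closed symmetric form with domain $\Wc$ such that $\Ec(v):=\Ec(v,v)\geq\|\na v\|_2^2$.

\begin{definition}\label{defNS}
A weak solution for $(\Wc,\Ec)$ with initial velocity $u_0\in\overline\Wc$ is a field $u\in C_w([0,\infty);\overline\Wc)\cap L^2_\loc([0,\infty);\Wc)$ such that, for all $\f\in\Wc$ and $t\geq0$,
\begin{equation}\label{weak}
\int u(t)\cdot\f+\nu\int_0^t\Ec(u,\f)-\int_0^t\!\!\int(u\otimes u):\na\f=\int u_0\cdot\f .
\end{equation}
It is a Leray solution if moreover
\begin{equation}\label{energy}
\|u(t)\|_2^2+2\nu\int_0^t\Ec(u)\leq\|u_0\|_2^2\quad\text{for all }t\geq0 .
\end{equation}
When $\Wc=\Vc(\OM)$ and $\Ec(v)=\|\na v\|_2^2$, we speak of solutions of the Navier-Stokes equations on $\OM$.
\end{definition}

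Since \eqref{weak} gives $\pd_tu\in L^{4/3}_\loc([0,\infty);\Wc')$, time dependent test functions may be used as well. Hence Leray solutions on $\OM$ are the solutions considered in \cite{lacave}. They exist for every open set $\OM\subset\R^3$ and every $u_0\in\Hc(\OM)$ (see \cite{lacave} and \cite[Chap.~III]{temam}).

\subsection{Main results}

For the Laplace equation, the effect of arbitrary obstacles is well understood. Let $\mu$ be a nonnegative Borel measure on $\R^3$, possibly infinite, which vanishes on sets of zero capacity. Elements of $H^1$ are identified with their quasi-continuous representatives. We say that $\Cc_n$ {\it $\gamma$-converges} to $\mu$ if, for every scalar $f\in H^1(\R^3)$:
\begin{itemize}
\item[($\gamma$1)] $\int f^2d\mu\leq\liminf\|\na(f_n-f)\|_2^2$ whenever, along a subsequence, $f_n\in H^1_0(\OM_n)$ and $f_n\wto f$ in $H^1$;
\item[($\gamma$2)] if $\int f^2d\mu<\infty$, there are $f_n\in H^1_0(\OM_n)$ with $f_n\wto f$ in $H^1$ and $\|\na(f_n-f)\|_2^2\to\int f^2d\mu$.
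\end{itemize}
By the compactness theorem of Dal Maso and Mosco \cite{DMM}, {\it every sequence of obstacles has a $\gamma$-convergent subsequence}. (The theorem is often stated in a bounded domain. The form above follows by using a cutoff equal to $1$ near $\overline B_{r_0}$.) We set
\[
\Wc_\mu:=\Bigl\{v\in H^1(\R^3)^3\ :\ \diver v=0,\ \int|v|^2d\mu<\infty\Bigr\}.
\]
For an obstacle $\Cc$, we denote by $\infty_\Cc$ the measure which is infinite on the sets meeting $\Cc$ in a set of positive capacity, and zero on the others.

In Section \ref{sect stab} we show that the scalar object $\mu$ controls the fluid.

\begin{theorem}\label{main 1}
Assume that $\Cc_n$ $\gamma$-converges to $\mu$. There exist a subsequence and a symmetric bilinear form $\Bc$ on $\Wc_\mu$, which depend only on the obstacles, such that
\begin{equation}\label{two sided}
\int|v|^2d\mu\leq\Bc(v,v)\leq C\int|v|^2d\mu\qquad\text{for all }v\in\Wc_\mu,
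\end{equation}
with an absolute constant $C$, and such that the following holds with $\Ec(v):=\|\na v\|_2^2+\Bc(v,v)$.

Let $u^n$ be Leray solutions on $\OM_n$ whose initial velocities $u^n_0$ converge weakly in $L^2$, and let $u_0$ be the projection of their limit onto $\overline{\Wc_\mu}$. Then a subsequence of $u^n$ converges, weakly-$*$ in $L^\infty(\R^+;L^2)$ and strongly in $L^2_\loc([0,\infty)\times\R^3)$, to a weak solution for $(\Wc_\mu,\Ec)$ with initial velocity $u_0$. It is a Leray solution if $u_0^n\to u_0$ strongly in $L^2$.

If $\mu=\infty_\Cc$, the limit system is the Navier-Stokes system on $\R^3\setminus\Cc$.
\end{theorem}

The last assertion contains the stability result of \cite[Section 2]{lacave}, where $\Cc_n\supset\Cc$ converges to $\Cc$ in the Hausdorff sense. Friction terms of Brinkman type have been computed for particular geometries: periodic or well separated holes \cite{allaire,FNN}, random balls \cite{GH} and, recently, slender bodies and trusses \cite{HH1,HH2}. Theorem \ref{main 1} applies to all geometries, but it gives $\Bc$ only up to the constant in \eqref{two sided}. In particular we do not prove that $\Bc$ is local.

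\medskip

We now turn to removability. We use the Sobolev capacity (see \cite{henrot})
\[
\capa(\Cc):=\inf\bigl\{\|\psi\|^2_{H^1(\R^3)}\ :\ \psi\geq1\text{ a.e. near }\Cc\bigr\}.
\]
Iftimie and Kelliher \cite{IK} treated obstacles shrinking to a point. The case of an injective $C^2$ curve in \cite{lacave} uses the Bogovskii operator in the complement of the curve. Bella, Feireisl and Oschmann \cite{BFO} work, in a low Mach number setting, under the abstract hypothesis that solenoidal test fields can be approximated by solenoidal fields vanishing on the obstacles. They verify it for separated balls whose radii have a small sum, and they deduce it from its scalar analogue for uniformly John domains. Section \ref{sect rem} shows that capacity alone decides the question.

\begin{theorem}\label{main 2}
Let $\Cc_n$ be any sequence of obstacles, let $v_0\in\Hc(\R^3)$, and let $u^n$ be a Leray solution on $\OM_n$ with initial velocity $\Pb_{\OM_n}v_0$.
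\begin{itemize}
\item[(a)] If $\capa(\Cc_n)\to0$, then a subsequence of $u^n$ converges, weakly-$*$ in $L^\infty(\R^+;L^2)$ and strongly in $L^2_\loc([0,\infty)\times\R^3)$, to a Leray solution on $\R^3$ with initial velocity $v_0$.
\item[(b)] Conversely, assume that $v_0\in H^3$ has no zero in $\overline B_{r_0}$. If $u^n$ converges weakly-$*$ in $L^\infty(\R^+;L^2)$ to a Leray solution on $\R^3$ with initial velocity $v_0$, then $\capa(\Cc_n)\to0$.
\end{itemize}
\end{theorem}

Thus a compact set is removable if and only if its capacity is zero. Part (a) applies whenever $\Cc_n$ converges to such a set in the Hausdorff sense. This includes all compact sets of finite one-dimensional Hausdorff measure \cite[Theo 2.6.16]{ziemer}, and hence all rectifiable curves. The obstacles may also become dense in a ball: one can take $o(|\log r_n|)$ tubes of radius $r_n\to0$ around curves of bounded length, in any position.

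\medskip

Both theorems come from the following result, proved in Section \ref{sect approx}. It says that imposing incompressibility on an approximating sequence costs at most a constant factor.

\begin{theorem}\label{main 3}
Let $N\geq2$, and let $\OM_n\subset\R^N$ be open sets which are all contained in a fixed ball, or whose complements are all contained in a fixed ball. Let $u_n\in H^1_0(\OM_n)^N$ converge weakly in $H^1(\R^N)$ to a divergence free field $u$. Then there exist $v_n\in V(\OM_n)$ such that $v_n\to u$ in $L^2$ and
\[
\limsup_{n\to\infty}\|\na(v_n-u)\|_2\leq C_N\limsup_{n\to\infty}\|\na(u_n-u)\|_2 ,
\]
where $C_N$ depends only on $N$.
\end{theorem}

For constant sequences this gives the following.

\begin{corollary}\label{density}
If $\OM\subset\R^N$, $N\geq 2$, is open, and is bounded or has bounded complement, then
\[
\Vc(\OM)=\{u\in H^1_0(\OM)^N:\diver u=0\}.
\]
\end{corollary}

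This identity is classical for bounded Lipschitz domains, and it fails for some smooth domains with unbounded boundary \cite{heywood}. For general bounded open sets it was, to our knowledge, an open problem; see \cite[Sections III.4 and III.7]{galdi} and \cite{DNW}. The closest result is due to Del Nin and Wu \cite{DNW}. Extending an observation of \v Sver\'ak, they prove it in the plane when $\R^2\setminus\OM$ is a finite disjoint union of closed sets, each connected or Ahlfors regular of dimension less than two.

No Bogovskii operator with uniform bounds exists on general sets $\OM_n$, so we argue differently. We first find a rough divergence free field which is close to $u_n$ and bounded pointwise by $|u_n|$. We then regularize it, one scale at a time, keeping the pointwise bound up to a constant. The open set never enters this construction. The use of pointwise majorants is inspired by Netrusov's approach to scalar spectral synthesis \cite[Chap.~10]{AH}. At each scale we use the duality between flows and cuts, whose continuous form is due to Strang \cite{strang}.

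\medskip

{\it Notation:} $\|\cdot\|_p$ is the norm of $L^p(\R^N)$, and the Fourier transform is unitary. We fix $\chi_1\in C_c^\infty(B_2)$ with $0\leq\chi_1\leq1$ and $\chi_1=1$ on $B_1$, and we set $\chi_r=\chi_1(\cdot/r)$. For a divergence free $v\in H^1(\R^N)$, let $\Tc_rv$ be the field $\chi_rv$ corrected by the Bogovskii operator of the annulus $B_{2r}\setminus\overline B_r$ \cite[Section III.3]{galdi}. It is divergence free, equal to $v$ in $B_r$ and zero outside $B_{2r}$. It tends to $v$ in $H^1$ as $r\to\infty$, and
\begin{equation}\label{trunc}
\|\Tc_rv\|_2\leq C\|v\|_{L^2(B_{2r})},\qquad\|\na\Tc_rv\|_2\leq\|\na v\|_2+Cr^{-1}\|v\|_{L^2(B_{2r})}.
\end{equation}

\section{Approximation of divergence free fields}\label{sect approx}

In this section $N\geq2$ is arbitrary.

\subsection{Extraction of a divergence free part}

In the language of Smirnov's decomposition \cite{smirnov}, the first lemma says that $u_n$ consists mostly of cycles. In the proof, the values of a function are concentrated on a few intervals, as in the compactness argument of \cite{FS}.

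\begin{lemma}\label{cycles}
Let $u_n$ be smooth vector fields, supported in a fixed ball and bounded in $H^1$, with $\diver u_n\wto0$ in $L^2$. Then there are divergence free fields $w_n\in L^2$ such that $|w_n|\leq|u_n|$ and $\|w_n-u_n\|_2\to0$.
\end{lemma}

\begin{proof}
The set $\{w:|w|\leq|u_n|\}$ is convex and weakly compact in $L^2$. By the minimax theorem, the distance from $u_n$ to the divergence free elements of this set is
\[
\min_{|w|\leq|u_n|}\ \sup_{\f,p}\int\bigl((u_n-w)\cdot\f+w\cdot\na p\bigr)=\sup_{\f,p}\int\bigl(u_n\cdot\f-|u_n||\f-\na p|\bigr),
\]
where $\|\f\|_2\leq1$ and $p\in C_c^\infty(\R^N)$. If the lemma is false, then along a subsequence there are such $\f_n$, $p_n$ and a number $\delta>0$ with
\begin{equation}\label{absurd}
\int\bigl(u_n\cdot\f_n-|u_n||\f_n-\na p_n|\bigr)\geq\delta .
\end{equation}
In particular $\int|u_n||\na p_n|\leq2\|u_n\|_2\leq C$.

Let $N'=N/(N-1)$ and $a_i=\|u_n\one_{\{i\leq p_n<i+1\}}\|_{N'}$ for $i\in\mathbb Z$. The Sobolev inequality in $W^{1,1}$, applied to the product of $u_n$ with a cutoff function of $p_n$, gives
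\[
\sum_ia_i\leq C\sum_i\int_{\{i-1\leq p_n\leq i+2\}}\bigl(|\na u_n|+|u_n||\na p_n|\bigr)\leq C .
\]
Let $S_n$ be the union of the $k$ intervals $[i,i+1)$ with the largest $a_i$. The other $a_i$ are at most $C/k$, so $\|u_n\one_{\{p_n\notin S_n\}}\|_{N'}\leq Ck^{-1/N}$. Since $u_n$ is bounded in some $L^q$ with $q>2$, we can fix $k$, independent of $n$, such that $\|u_n\one_{\{p_n\notin S_n\}}\|_2\leq\delta/2$. The Lipschitz function $q_n(x):=|S_n\cap(-\infty,p_n(x))|$ satisfies $0\leq q_n\leq k$ and $\na q_n=\one_{\{p_n\in S_n\}}\na p_n$ a.e.

Given $s>0$, choose a smooth $\eta:[0,\infty)\to[0,1]$ which vanishes near $0$, equals $1$ on $[s,\infty)$, and satisfies $t|\eta'(t)|\leq s$. Put $\beta_n=\eta(|u_n|)\one_{\{p_n\in S_n\}}$. As $\beta_nu_n\cdot(\f_n-\na p_n)\leq|u_n||\f_n-\na p_n|$, we deduce from \eqref{absurd} that
\begin{align*}
\delta&\leq\int(1-\beta_n)u_n\cdot\f_n+\int\eta(|u_n|)u_n\cdot\na q_n\\
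&\leq\frac\delta2+Cs+Cks-\int q_n\eta(|u_n|)\diver u_n .
\end{align*}
For fixed $s$, the functions $q_n\eta(|u_n|)$ are supported in a fixed ball and bounded in $L^\infty\cap W^{1,1}$, because $\eta(t)\leq C_st$. They are therefore precompact in $L^2$, and the last integral tends to $0$. For small $s$ this is a contradiction.
\end{proof}

\subsection{Regularization under a pointwise bound}

For $\ell>0$ we use the seminorm
\[
[f]_\ell:=\Bigl(\int\min(1,\ell^2|\xi|^2)\,|\widehat{\na f}(\xi)|^2d\xi\Bigr)^{1/2}\leq\|\na f\|_2 ,
\]
which tends to $0$ with $\ell$. The next proposition is the main step of the paper.

\begin{proposition}\label{regul}
There exist a constant $C$ and a function $\Phi\in C_c^\infty(\R^N)$ with $\Phi\geq0$ and $\int\Phi=1$, both depending only on $N$, with the following property. Let $f\geq0$ be bounded, and equal to a constant plus a function of $H^1(\R^N)$. Let $w$ be a measurable divergence free field with $|w|\leq f$. Then, for every $\ell>0$, there is a divergence free field $v$ such that
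\[
|v|\leq Cf\quad\text{a.e.},\qquad\ell^{-1}\|v-\Phi_\ell*w\|_2+\|\na(v-\Phi_\ell*w)\|_2\leq C[f]_\ell ,
\]
where $\Phi_\ell=\ell^{-N}\Phi(\cdot/\ell)$.
\end{proposition}

At each scale we shall use the following lemma, proved in Appendix \ref{app}. It says that a flow can be slowed down, or even stopped, on a set of small perimeter, if it may be slightly faster elsewhere.

\begin{lemma}\label{reroute}
For every $\kappa\geq1$ there is $c_0=c_0(N,\kappa)>0$ with the following property. Let $T\geq1$, let $O\subset\R^N$ be open, let $\tau:\R^N\to[0,1]$ be locally Lipschitz, and let $u$ be a continuous field on $\R^N$ with $\diver u\in L^\infty_\loc$. Let the functions $R>0$, $\e$ and the field $b$ be continuous on $O$, with $R\in L^2(O)$ and
\[
|b|\leq R/2,\qquad|u-b|\leq R,\qquad|\diver u|\leq\kappa R,\qquad e^{-T}\leq\e\leq1\qquad\text{in }O.
\]
Assume that, for every $x\in\supp u$:
\begin{itemize}
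\item[(i)] $B(x,5)\subset O$, and on this ball $\sup R\leq\kappa\inf R$ and $\sup\e\leq\kappa\inf\e$;
\item[(ii)] $\int_{B(x,5)}(\tau+|\na\tau|)\leq c_0T^{-N-1}\e(x)$;
\item[(iii)] either $\diver u=0$ in $B(x,1)$, or $\tau\leq1/2$ in $B(x,1)$.
\end{itemize}
Then there is a field $u'\in L^2(\R^N)$, vanishing outside $O$, such that $\diver u'=\diver u$ in $\R^N$ and
\begin{equation}\label{constraint}
u'(x)\in(1+\e(x))(1-\tau(x))\,\overline B(b(x),R(x))\quad\text{for a.e. }x\in O.
\end{equation}
\end{lemma}

Here $\lambda\overline B(b,R)=\overline B(\lambda b,\lambda R)$ is the dilation of the ball with respect to the origin.

\begin{proof}[Proof of Proposition \ref{regul}]
By scaling we take $\ell=1$. We assume that $f$ is not constant, since otherwise $v=\Phi*w$ works. A large number $\La\geq2$, depending only on $N$, will be fixed in Step 4. Until then, the constants $C$ depend only on $N$ and {\it not} on $\La$.

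\medskip
\noindent{\it Step 1: majorants at each scale.} Let $\phi\in C_c^\infty(B_1)$ be radial and nonnegative, and let $J(x)=c_Ne^{-|x|}$, both with integral $1$. For $k\geq0$ put $\phi_k=\La^{kN}\phi(\La^k\cdot)$, $J_k=\La^{kN}J(\La^k\cdot)$ and
\begin{gather*}
w_k=\phi_k*w,\qquad f_k=J_k*f,\qquad e_k=|f-f_k|+|f-\phi_{k+1}*f|,\\
d_k=\Bigl(\La^N\sum_{j\geq k}\La^{\frac32(j-k)}J_k*e_j^2\Bigr)^{1/2}.
\end{gather*}
Clearly $|w_k|\leq Cf_k$. Both kernels are even, so the Fourier multipliers in $e_k$ are bounded by $C\min(1,\La^{-2k}|\xi|^2)$. Plancherel's theorem gives $\sum_k\La^{2k}\|e_k\|_2^2\leq C[f]_1^2$. Since $3/2<2$, it follows that
\begin{equation}\label{P0}
\sum_{k\geq0}\La^{2k}\|d_k\|_2^2\leq C\La^N[f]_1^2 .
\end{equation}
The functions $f_k$ and $d_k$ are positive and $C^1$. From $|\na J|\leq J$, $J_{k+1}\leq\La^NJ_k$ and $J_k*J_{k+1}\leq2^NJ_k$ we get
\begin{gather}
|\na\log f_k|\leq\La^k,\qquad|\na\log d_k|\leq\La^k/2,\label{P1}\\
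d_{k+1}\leq\La^{N/2}d_k,\qquad J_k*d_{k+1}^2\leq2^N\La^{-3/2}d_k^2 .\label{P2}
\end{gather}
We also have $f_{k+1}-f_k=J_{k+1}*(f-f_k)-J_k*(f-f_{k+1})$ and $\phi_{k+1}*f_k-f_k=J_k*(\phi_{k+1}*f-f)$. By Jensen's inequality,
\begin{equation}\label{P3}
|f_{k+1}-f_k|\leq2d_k,\qquad|\phi_{k+1}*f_k-f_k|\leq d_k .
\end{equation}

\medskip
\noindent{\it Step 2: the induction.} Let $L=100e^{15}$, and let $K$ be a large constant which depends only on $N$, and not on $\La$. We construct divergence free fields $v_k$ such that, almost everywhere,
\begin{equation}\label{Hk}
v_k=w_k\ \text{ on }\{f_k\leq Ld_k\},\qquad|v_k|\leq K(f_k-10d_k)\ \text{ on }\{f_k>Ld_k\},
\end{equation}
and
\begin{equation}\label{increment}
|v_{k+1}-\phi_{k+1}*v_k|\leq C\La^{N/2}d_k .
\end{equation}
For $K$ large we have
\begin{equation}\label{wk}
|w_k|\leq Kf_k/4,\qquad\text{and hence}\qquad|w_k|\leq K(f_k-10d_k)\ \text{ on }\{f_k>100d_k\}.
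\end{equation}
So we can start with $v_0=w_0$. After a dilation by $\La^k$, the passage from $k$ to $k+1$ becomes the passage from $0$ to $1$. In Steps 3 to 5, we therefore let $v_0$ be any divergence free field satisfying \eqref{Hk} for $k=0$, and we construct $v_1$.

\medskip
\noindent{\it Step 3: a first approximation of $v_1$.} As $\phi$ is radial, the field $\beta=\na\Delta^{-1}(\delta_0-\phi)$ is supported in $\overline B_1$, and $|\beta|\leq C|x|^{1-N}$. Let $G=\phi_1*\beta$, and consider the smooth antisymmetric matrix $A^{ij}=G^j*w^i-G^i*w^j$. Since $\diver w=0$, its divergence, taken row by row, is
\[
\diver A=w_1-\phi_1*w_0 .
\]
The field $G$ is supported in $\overline B_2$, with $\|G\|_1\leq C$ and $|G|\leq C\La^NJ$. Using $|w|\leq f_0+e_0$ and the Cauchy-Schwarz inequality, together with \eqref{P1} and \eqref{P3}, we obtain
\begin{equation}\label{Abound}
|A|+|\diver A|\leq C(f_0+d_0).
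\end{equation}
The function $\rho=\log(f_0/(Ld_0))$ is $C^1$ and $|\na\rho|\leq2$. Let $\chi$ be a smooth function of $\rho$, with values in $[0,1]$, such that $\chi=1$ for $\rho\leq-4$, $\chi=0$ for $\rho\geq-3$, and $|\na\chi|\leq4$. Define
\[
y=\phi_1*v_0+\diver(\chi A),\qquad z=y-w_1=\phi_1*(v_0-w_0)-\diver((1-\chi)A).
\]
These fields are continuous, and they are divergence free because $A$ is antisymmetric. As $f_0\leq Ld_0$ on $\supp\chi$,
\begin{equation}\label{y close}
|y-\phi_1*v_0|\leq Cd_0 .
\end{equation}
By \eqref{Hk}, $\phi_1*(v_0-w_0)$ vanishes on $\{\rho\leq-2\}$. Hence $\supp z\subset\{\rho\geq-4\}$, and for every $x\in\supp z$ the ball $B(x,5)$ lies in
\[
O:=\{\rho>-15\}=\{f_0>100d_0\}.
\]
Set $h=K(f_1-d_0)$. We claim that, if $K$ is large enough,
\begin{equation}\label{h}
0.97Kf_0\leq h\leq1.01Kf_0,\qquad|w_1|\leq h/2,\qquad|y|\leq h\qquad\text{in }O.
\end{equation}
The first two assertions follow from \eqref{P3} and \eqref{wk}. At a point of $O$ where $\rho\leq-3$ we have $y=w_1-\diver((1-\chi)A)$, so $|y|\leq Cf_0\leq h$ by \eqref{Abound}. This fixes $K$. At a point $x$ where $\rho>-3$ we have $y=\phi_1*v_0$ and $B(x,1)\subset O$. By \eqref{Hk} and \eqref{wk}, $|v_0|\leq K(f_0-10d_0)$ a.e. in $O$. So \eqref{P1} and \eqref{P3} give, at $x$,
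\[
|y|\leq K(f_0+d_0-10e^{-1/2}d_0)\leq K(f_0-3d_0)\leq h .
\]

\medskip
\noindent{\it Step 4: correction where $d_1$ is not small compared with $d_0$.} Let $M=8e^4L\La^{N/2}$ and
\[
\theta=\min\Bigl(1,\frac{(4Ld_1-100d_0)_+}{f_0}\Bigr),\qquad\Theta=\min\Bigl(1,\frac{Md_0}{f_0}\Bigr).
\]
We want to reduce $z$ by the fraction $\theta$ while modifying only the fraction $\Theta$ of it. To do so, we apply Lemma \ref{reroute} with $\kappa=e^{20}$, $T=\log(4M)$ and
\[
u=\Theta z,\qquad b=-\Theta w_1,\qquad R=\Theta h,\qquad\tau=\frac\theta\Theta,\qquad\e=\frac{d_0}{4f_0\Theta}=\frac14\max\Bigl(\frac{d_0}{f_0},\frac1M\Bigr).
\]
Let us check the assumptions. By \eqref{h}, in $O$ we have $|b|\leq R/2$, $|u-b|=\Theta|y|\leq R$ and $|\diver u|=|\na\Theta\cdot z|\leq3R$. Moreover $e^{-T}\leq\e\leq1$ and $R\leq2KMd_0\in L^2$ there. Condition (i) follows from \eqref{P1} and \eqref{h}.

By \eqref{P2}, $\theta\leq\frac12e^{-4}Md_0/f_0$. In particular $\tau\leq1$. If $Md_0/f_0\geq1$ throughout a unit ball, then $u=z$ is divergence free there. Otherwise $Md_0/f_0\leq e^4$ throughout this ball, and then $\theta\leq\Theta/2$ there. This is (iii).

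Finally, $\tau$ vanishes unless $d_1>25d_0/L$. Hence, by \eqref{P1},
\[
\tau+|\na\tau|\leq C\La\frac{d_1}{f_0\Theta}\one_{\{d_1>25d_0/L\}}\leq C\La\,\e\,\frac{d_1^2}{d_0^2}\qquad\text{a.e.}
\]
The second inequality in \eqref{P2} now gives
\[
\int_{B(x,5)}(\tau+|\na\tau|)\leq C\La^{-1/2}\e(x).
\]
Since $T\leq C\log\La$, we can fix $\La$ so large that $C\La^{-1/2}\leq c_0T^{-N-1}$. Then (ii) holds.

With the field $u'$ given by the lemma, we define
\[
v_1=y+u'-u=w_1+(1-\Theta)z+u' .
\]
It is divergence free. The difference $u'-u$ vanishes outside $O$, and $|u'-u|\leq5R\leq10KMd_0$ in $O$. With \eqref{y close}, this proves \eqref{increment}.

\medskip
\noindent{\it Step 5: $v_1$ satisfies \eqref{Hk}.} Outside $O$ we have $v_1=w_1$. In $O$ we have $z\in\overline B(-w_1,h)$, so \eqref{constraint} gives
\[
v_1-w_1\in\lambda\overline B(-w_1,h),\qquad\lambda=1-\theta+\e(\Theta-\theta).
\]
If $\theta=1$, then $\Theta=1$ and $\lambda=0$, so that $v_1=w_1$. This is the case at each point of $O$ where $f_1\leq Ld_1$, because there $4Ld_1\geq4f_1\geq f_0+100d_0$. The first part of \eqref{Hk} follows.

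In view of \eqref{wk}, it remains to prove the second part at the points of $O$ where $\theta<1$. By \eqref{h},
\[
|v_1|\leq\lambda h+|1-\lambda|\frac h2\leq h-\frac{\theta h}2+\frac32\e\Theta h\leq K\Bigl(f_1-\frac{d_0}2-\frac{\theta f_0}4\Bigr).
\]
This is enough, because
\[
\frac{d_0}2+\frac{\theta f_0}4=\frac{d_0}2+(Ld_1-25d_0)_+\geq\frac{Ld_1}{50}\geq10d_1 .
\]

\medskip
\noindent{\it Step 6: passage to the limit.} We return to the whole sequence, with $v_0=w_0$. Let $g_k=v_{k+1}-\phi_{k+1}*v_k$. Then
\begin{equation}\label{sum}
\phi_{m+1}*v_m=\phi_{m+1}*\dots*\phi_0*w+\sum_{k=0}^{m-1}\phi_{m+1}*\dots*\phi_{k+2}*g_k .
\end{equation}
The kernels $\phi_{m+1}*\dots*\phi_0$ converge uniformly to a smooth probability density $\Phi$ supported in $\overline B_2$. The Fourier transform of the last sum is bounded by $C\sum_k|\hat\phi(\La^{-k-2}\xi)||\hat g_k(\xi)|$, and
\[
\sup_\xi\ \sum_{k\geq0}\La^{-2k}(1+|\xi|^2)|\hat\phi(\La^{-k-2}\xi)|^2<\infty .
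\]
By the Cauchy-Schwarz inequality, \eqref{increment} and \eqref{P0}, the sum in \eqref{sum} has $H^1$ norm at most $C[f]_1$. Along a subsequence, $\phi_{m+1}*v_m$ thus converges weakly in $L^2_\loc$ to a divergence free field $v$ with $\|v-\Phi*w\|_{H^1}\leq C[f]_1$. Finally $|v_m|\leq Kf_m$ and $\phi_{m+1}*f_m\to f$ in $L^2_\loc$, so $|v|\leq Kf$.
\end{proof}

\subsection{Proof of Theorem \ref{main 3}}

Let $\alpha=\limsup\|\na(u_n-u)\|_2$. We first reduce to fields supported in a fixed ball. Suppose that $\R^N\setminus\OM_n\subset B_r$ for all $n$. The field $u-\Tc_{2r}u$ vanishes in $B_{2r}$. Truncating it at a large radius and mollifying, we see that it belongs to $\Vc(\R^N\setminus\overline B_r)\subset\Vc(\OM_n)$. It is therefore enough to approximate $\Tc_{2r}u$. This field is the weak limit of $\Tc_{2r}u+\chi_r(u_n-u)\in H^1_0(\OM_n)$, and this replacement does not increase $\alpha$.

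By density, we may now assume that $u_n\in C_c^\infty(\OM_n)$, with supports in a fixed ball. Lemma \ref{cycles} gives divergence free fields $w_n\to u$ in $L^2$ with $|w_n|\leq|u_n|$. We apply Proposition \ref{regul} to $w_n$ and $f=|u_n|$, and we call $v_{n,\ell}$ the resulting field. It lies in $H^1$, is divergence free, and vanishes outside the compact set $\supp u_n\subset\OM_n$. By mollification, $v_{n,\ell}\in\Vc(\OM_n)$.

Let $s_n=u_n/|u_n|$ and $s=u/|u|$, with the convention $0/0=0$. Then
\[
\pd_i(|u_n|-|u|)=s_n\cdot\pd_i(u_n-u)+(s_n-s)\cdot\pd_iu .
\]
The last term tends to $0$ in $L^2$, because $s_n\to s$ in measure on $\{u\neq0\}$ and $\na u=0$ a.e. on $\{u=0\}$. Hence $\limsup_n[\,|u_n|\,]_\ell\leq[\,|u|\,]_\ell+\alpha$. For fixed $\ell$ we also have $\Phi_\ell*w_n\to\Phi_\ell*u$ in $H^1$. Therefore
\begin{align*}
\limsup_n\|v_{n,\ell}-u\|_2&\leq\|\Phi_\ell*u-u\|_2+C\ell\bigl([\,|u|\,]_\ell+\alpha\bigr),\\
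\limsup_n\|\na(v_{n,\ell}-u)\|_2&\leq\|\na(\Phi_\ell*u-u)\|_2+C\bigl([\,|u|\,]_\ell+\alpha\bigr).
\end{align*}
As $\ell\to0$, the right-hand sides tend to $0$ and to $C\alpha$ respectively. We conclude by a diagonal choice $\ell=\ell_n$ and by the density of $V(\OM_n)$ in $\Vc(\OM_n)$. \qed

\section{Stability under $\gamma$-convergence}\label{sect stab}

In this section $N=3$ and we prove Theorem \ref{main 1}.

\subsection{Convergence of the viscous energy}

Consider on $L^2(\R^3)^3$ the functionals equal to $\|\na v\|_2^2$ on $\Vc(\OM_n)$ and to $+\infty$ elsewhere. By \cite[Theo 8.5 and 11.10]{DM}, a subsequence $\Gamma$-converges in $L^2$ to a lower semicontinuous quadratic form $\Ec$ with values in $[0,\infty]$. This means two things. First, $\Ec(v)\leq\liminf\|\na v_n\|_2^2$ whenever $v_n\in\Vc(\OM_n)$ tends to $v$ in $L^2$, also along further subsequences. Second, if $\Ec(v)<\infty$ there is such a sequence with $\|\na v_n\|_2^2\to\Ec(v)$, called a recovery sequence.

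If $v_n\wto v$ in $H^1$, then
\begin{equation}\label{split}
\|\na v_n\|_2^2=\|\na v\|_2^2+\|\na(v_n-v)\|_2^2+o(1).
\end{equation}
If $\Ec(v)<\infty$, we apply ($\gamma$1) to the components of a recovery sequence. We find that $v\in\Wc_\mu$ and $\Ec(v)\geq\|\na v\|_2^2+\int|v|^2d\mu$. Conversely, if $v\in\Wc_\mu$, then ($\gamma$2) and Theorem \ref{main 3} give $\Ec(v)\leq\|\na v\|_2^2+C_3^2\int|v|^2d\mu$. So $\Ec$ is a closed form with domain $\Wc_\mu$, and $\Bc(v,v):=\Ec(v)-\|\na v\|_2^2$ satisfies \eqref{two sided}.

If $\mu=\infty_\Cc$, then $\Bc=0$ and $\Wc_\mu$ consists of the divergence free fields of $H^1$ which vanish quasi everywhere on $\Cc$. These are the divergence free fields of $H^1_0(\R^3\setminus\Cc)$ \cite{henrot}. By Corollary \ref{density}, $\Wc_\mu=\Vc(\R^3\setminus\Cc)$. This is the last assertion of the theorem.

Now let $v_n\in\Vc(\OM_n)$ converge only weakly in $H^1$ to $v$. The field $\tilde v_n=v+\Tc_{r_0}(v_n-v)$ belongs to $\Vc(\OM_n)$ by Corollary \ref{density}. By \eqref{trunc} and \eqref{split}, it tends to $v$ in $L^2$ and $\|\na\tilde v_n\|_2^2\leq\|\na v_n\|_2^2+o(1)$. Hence we still have
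\begin{equation}\label{liminf}
\Ec(v)\leq\liminf\|\na v_n\|_2^2 .
\end{equation}
The same construction gives each $\f\in\Wc_\mu$ a recovery sequence $\f_n$ with $\f_n=\f$ outside $B_{2r_0}$. We apply \eqref{liminf} to $\f_n+sv_n$, subtract $\Ec(\f)$, divide by $s$ and let $s\to0^\pm$. This yields
\begin{equation}\label{pairing}
\int\na v_n:\na\f_n\to\Ec(v,\f).
\end{equation}

\subsection{Time evolution}\label{time}

By \eqref{energy}, $u^n$ is bounded in $L^\infty(\R^+;L^2)$ and $\na u^n$ is bounded in $L^2(\R^+\times\R^3)$. Let $0<h\leq1$. For a.e. $t$, we may use $\f=u^n(t+h)-u^n(t)$ in \eqref{weak} between the times $t$ and $t+h$. As $\|u^n\|_4^2\leq C\|u^n\|_2^{1/2}\|\na u^n\|_2^{3/2}$, we get
\[
\|\f\|_2^2\leq\|\na\f\|_2\int_t^{t+h}\bigl(\nu\|\na u^n\|_2+\|u^n\|_4^2\bigr)\leq Ch^{1/4}\bigl(\|\na u^n(t+h)\|_2+\|\na u^n(t)\|_2\bigr).
\]
After integration in $t$, the Riesz-Kolmogorov theorem shows that $u^n$ is precompact in $L^2_\loc([0,\infty)\times\R^3)$, whatever the obstacles are. We extract a subsequence which converges to some $u$ in this space and weakly-$*$ in $L^\infty(\R^+;L^2)$, and such that $u^n(t)\wto u(t)$ in $L^2$ for a.e. $t$.

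By \eqref{liminf} and Fatou's lemma, for a.e. $t$,
\begin{equation}\label{energy lim}
\|u(t)\|_2^2+2\nu\int_0^t\Ec(u)\leq\liminf\|u_0^n\|_2^2 .
\end{equation}
In particular $u\in L^2_\loc([0,\infty);\Wc_\mu)$.

Fix $\f\in\Wc_\mu$ and write \eqref{weak} for $u^n$ with the test function $\f_n$ above. The first term, for a.e. $t$, and the right-hand side converge because $\f_n\to\f$ in $L^2$. For the viscous term we apply \eqref{pairing} to $v_n=\int_0^tu^n$. For the nonlinear term, note that $u^n$ is bounded in $L^2(0,t;L^4)$ and, by interpolation, converges in $L^2(0,t;L^4_\loc)$. This suffices, since $\na\f_n\wto\na\f$ in $L^2$ and $\f_n=\f$ outside a fixed ball. Hence $u$ satisfies \eqref{weak} for a.e. $t$.

It follows that $t\mapsto\int u(t)\cdot\f$ agrees a.e. with a continuous function for each $\f\in\Wc_\mu$. Since $u$ is bounded in $L^2$, it has a representative in $C_w([0,\infty);\overline{\Wc_\mu})$, for which \eqref{weak} and \eqref{energy lim} hold for all $t$. If $u_0^n\to u_0$ strongly, then \eqref{energy lim} is \eqref{energy}. Theorem \ref{main 1} is proved. \qed

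\section{Viscous flow around obstacles of small capacity}\label{sect rem}

\subsection{Convergence of the initial velocity}\label{initial}

Assume that $\capa(\Cc_n)\to0$. Choose $\psi_n\to0$ in $H^1$ with $0\leq\psi_n\leq1$ and $\psi_n=1$ near $\Cc_n$. For $f\in C_c^\infty(\R^3)$, the functions $(1-\psi_n)f\in H^1_0(\OM_n)$ tend to $f$ in $H^1$. By density, $\Cc_n$ $\gamma$-converges to $\mu=0$.

By Theorem \ref{main 3}, every field of $V(\R^3)$ is then an $L^2$ limit of fields of $V(\OM_n)$. The same is true of every $v_0\in\Hc(\R^3)$. As $\Pb_{\OM_n}v_0$ is the point of $\Hc(\OM_n)$ closest to $v_0$, we conclude that
\[
\Pb_{\OM_n}v_0\to v_0\quad\text{strongly in }L^2(\R^3).
\]

\subsection{Proof of Theorem \ref{main 2}}

Part (a) follows from Subsection \ref{initial} and from Theorem \ref{main 1} with $\mu=0$.

For (b), let $u$ be the limit. By local existence in $H^3$ and weak-strong uniqueness (see \cite{RRS}), there are $T,c>0$ such that $u\in C([0,T];H^3)$, $u$ satisfies the energy equality on $[0,T]$, and $|u|\geq c$ on $[0,T]\times B_{r_0}$. Take any subsequence. By Subsection \ref{time}, after a further extraction and a slight decrease of $T$, we have $u^n\to u$ in $L^2_\loc([0,\infty)\times\R^3)$ and $u^n(T)\wto u(T)$ in $L^2$. Then
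\[
2\nu\limsup\int_0^T\|\na u^n\|_2^2\leq\|v_0\|_2^2-\|u(T)\|_2^2=2\nu\int_0^T\|\na u\|_2^2 ,
\]
so $\na u^n\to\na u$ strongly in $L^2((0,T)\times\R^3)$.

For $\f\in V(\OM_n)$ and $t\leq T$, the function $\chi_{r_0}|u(t)-\f|/c$ is at least $1$ near $\Cc_n$. Letting $\f$ tend to $u^n(t)$ in $H^1$ and integrating in time, we find
\[
T\capa(\Cc_n)\leq C\int_0^T\|u-u^n\|^2_{H^1(B_{2r_0})}\to0 .
\]
As the subsequence was arbitrary, $\capa(\Cc_n)\to0$. \qed

\subsection{Remark on the drag of an obstacle}

Theorem \ref{main 2} has a quantitative stationary counterpart. For a compact set $\Cc\subset\R^3$ and a unit vector $e$, define the Newtonian capacity and the Stokes drag by
\begin{align*}
\capa_0(\Cc)&=\inf\{\|\na\psi\|_2^2:\psi\in C_c^\infty(\R^3),\ 0\leq\psi\leq1,\ \psi=1\text{ near }\Cc\},\\
{\rm drag}(\Cc,e)&=\inf\{\|\na v\|_2^2:v-e\in H^1(\R^3),\ \diver v=0,\ v=0\text{ near }\Cc\}.
\end{align*}
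Then, with an absolute constant $C$,
\[
\capa_0(\Cc)\leq{\rm drag}(\Cc,e)\leq C\capa_0(\Cc).
\]
The first inequality follows by truncating and smoothing $1-v\cdot e$. For the second, take $\psi$ as above with $\supp\psi\subset B_r$, and let $w=e-\frac12\curl(\chi_r\,e\times x)$. This field is divergence free, vanishes in $B_r$, and is bounded by an absolute constant $C'$. Hence $|w|\leq f:=C'(1-\psi)$. Proposition \ref{regul} gives an admissible $v$ with
\[
\|\na v\|_2\leq C\|\na\psi\|_2+\|\na\Phi_\ell*(w-e)\|_2 ,
\]
and the last term tends to $0$ as $\ell\to\infty$.

\appendix

\section{Proof of Lemma \ref{reroute}}\label{app}

We write $\sigma=1-\tau$. The constants $C$ depend only on $N$ and $\kappa$.

\medskip
\noindent{\it Step 1: reduction to cuts.} It is enough to prove that
\begin{equation}\label{cut}
\int_{\pd E}u\cdot\hat n\leq\int_{\pd E\cap O}(1+\e)\,\sigma\,(R+b\cdot\hat n)
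\end{equation}
for every open set $E$, bounded or not, with smooth compact boundary and outer normal $\hat n$.

Indeed, let $p\in C_c^\infty(\R^N)$. By Sard's theorem, \eqref{cut} applies to $E=\{p>t\}$ for a.e. $t$, with $\hat n=-\na p/|\na p|$. The coarea formula then gives
\[
-\int u\cdot\na p\leq\int_O(1+\e)\sigma\bigl(R|\na p|-b\cdot\na p\bigr)=\max_{u'\in\mathcal A}\Bigl(-\int u'\cdot\na p\Bigr),
\]
where $\mathcal A$ is the set of fields which satisfy \eqref{constraint} and vanish outside $O$. This set is convex and weakly compact in $L^2$, so $\diver\mathcal A$ is convex and weakly-$*$ compact in $\mathcal D'(\R^N)$. The last inequality shows that no test function separates $\diver u$ from it. By the Hahn-Banach theorem, $\diver u\in\diver\mathcal A$.

\medskip
\noindent{\it Step 2: modification of the cut.} Fix $E$. Let $\delta\in(0,1/4)$ be small, depending only on $N$ and $\kappa$, and set
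\[
c=(\delta/T)^N,\qquad c_0=\delta^{N+1}.
\]
Let $m(x)=|E\cap B(x,1)|/|B_1|$. The set $Z=\{c\leq m\leq1-c\}$ is compact. We denote by $D$ the distance to $Z$, with $D=\infty$ if $Z$ is empty. The function $a=\one_{\{m>1/2\}}$ is locally constant outside $Z$. Put
\[
j=|\one_E-a|,\qquad\zeta=\min\Bigl(1,e^{-T}\bigl(e^{2T(D-2)_+}-1\bigr)\Bigr),\qquad\omega=\zeta+e^{-T}.
\]
Then $\zeta=0$ on $\{D\leq2\}$ and $\zeta=1$ on $\{D\geq3\}$. Moreover $|\na\zeta|\leq2T\omega$ and $\omega\leq2$, and $\omega\leq\zeta+\e$ in $O$.

We compare $\one_E$ with $q=(1-\zeta)\sigma\one_E+\zeta a$. The function
\[
\one_E-q=(1-\zeta)\tau\one_E+\zeta(\one_E-a)
\]
belongs to $BV$ and has compact support. In the sense of measures,
\[
\na q=-(1-\zeta)\sigma\,\hat n\,dS|_{\pd E}-(1-\zeta)\one_E\na\tau+(a-\sigma\one_E)\na\zeta ,
\]
and $|a-\sigma\one_E|\leq\sigma j+\tau$. Since $u$ is continuous and has locally bounded divergence, an integration by parts gives
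\[
\int_{\pd E}u\cdot\hat n=\int(\one_E-q)\diver u-\int u\cdot\na q .
\]
In $O$ we have $u\cdot\hat n\leq R+b\cdot\hat n$ and $|u|+|\diver u|\leq CR$. Therefore
\begin{equation}\label{main cut}
\int_{\pd E}u\cdot\hat n\leq\int_{\pd E\cap O}(1-\zeta)\sigma(R+b\cdot\hat n)+C\int_{\supp u}R\,(X_1+X_2+X_3),
\end{equation}
where
\[
X_1=T(\tau+|\na\tau|)\one_{\{D\leq3\}},\qquad X_2=T\omega\sigma j\,\one_{\{2<D\leq3\}},\qquad X_3=\omega j\,\one_{\{D>2,\ \diver u\neq0\}}.
\]

\medskip
\noindent{\it Step 3: local estimates.} Let $\{x_i\}$ be a maximal family of points of $\supp u$ at mutual distances at least $1$. The balls $U_i=B(x_i,1)$ cover $\supp u$, and the balls $B(x_i,5)$ have bounded overlap. Set
\[
I_i=\int_{\pd E\cap B(x_i,5)}(\zeta+\e)\sigma,\qquad Y_i=\int_{B(x_i,5)}(\tau+|\na\tau|).
\]
Assumption (ii) reads $TY_i\leq\delta c\,\e(x_i)$. We claim that
\begin{equation}\label{local}
\int_{U_i}(X_1+X_2+X_3)\leq C\delta I_i .
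\end{equation}

The terms $X_1$ and $X_2$ vanish on $U_i$ unless $D(x_i)\leq4$. In that case $B(x_i,5)$ contains a unit ball $U$ centered on $Z$. For every constant $t$ we have $\int_U|\one_E-t|\geq c|U|$. The Poincar\'e inequality for $\sigma\one_E$ on $U$ thus gives
\[
c\leq C\int_{\pd E\cap U}\sigma+CY_i .
\]
As $Y_i\leq\delta c$, the last term can be absorbed when $\delta$ is small. By (i) we obtain $c\,\e(x_i)\leq CI_i$, and so
\begin{equation}\label{Yi}
TY_i\leq C\delta I_i\qquad\text{if }D(x_i)\leq4 .
\end{equation}
This bounds the integral of $X_1$.

The terms $X_2$ and $X_3$ vanish on $U_i$ unless $D(x_i)>1$. In that case $a$ is constant on $U_i$, and $|\{j=1\}\cap U_i|\leq c|U_i|$. If $g\in BV(U_i)$ vanishes where $j=0$, the H\"older and Sobolev-Poincar\'e inequalities give
\begin{equation}\label{sob}
T\int_{U_i}|g|\leq CTc^{1/N}\int_{U_i}|\na g|=C\delta\int_{U_i}|\na g| .
\end{equation}
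For $g=\omega\sigma j$ we have $\int_{U_i}|\na g|\leq I_i+2Y_i+2T\int_{U_i}g$. For small $\delta$, \eqref{sob} yields $T\int_{U_i}\omega\sigma j\leq C\delta(I_i+Y_i)$. With \eqref{Yi}, this bounds the integral of $X_2$.

If $X_3$ does not vanish a.e. on $U_i$, then $\sigma\geq1/2$ on $U_i$ by (iii). For $g=\omega j$ we then have $\int_{U_i}|\na g|\leq2I_i+2T\int_{U_i}g$, and \eqref{sob} yields $\int_{U_i}\omega j\leq C\delta I_i$. This proves \eqref{local}.

\medskip
\noindent{\it Step 4: conclusion.} We multiply \eqref{local} by $R(x_i)$ and sum over $i$. By (i), and since $R\leq2(R+b\cdot\hat n)$, the last term of \eqref{main cut} is at most
\[
C\delta\int_{\pd E\cap O}(\zeta+\e)\,\sigma\,(R+b\cdot\hat n).
\]
We take $\delta$ so small that $C\delta\leq1$. As $(1-\zeta)+(\zeta+\e)=1+\e$, we obtain \eqref{cut}. \qed

\end{document}
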